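\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\T}{\mathbb T}
\newcommand{\df}{\operatorname{def}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\q}{$\quad\bullet$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\title{The homotopy classification of almost commuting unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider finitely many unitary $N\times N$ matrices, some prescribed pairs of which commute up to $\delta$ in the operator norm. We prove that two such tuples can be connected by a path of $N\times N$ tuples with commutators at most $C\delta$ if and only if they have the same Chern numbers. No direct summands are added, and $C$ depends only on which pairs are prescribed. We also determine, up to constants, the possible values of the Chern numbers.

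When all pairs almost commute we classify continuous families as well, with a polynomial estimate. This gives the homotopy groups of the space of almost commuting tuples, modulo the classes which die when $\delta$ is increased. They pass from connective to periodic $K$-homology of the torus in finitely many steps, which occur at $\delta\asymp N^{-1/i}$, $i=1,2,\ldots$

The linear estimate comes from two opposite changes of scale. One magnifies a piece of the joint spectrum, reducing the size and increasing the commutators. The other samples an almost flat bundle on a fine lattice and undoes both effects.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\Gamma$ be a finite simple graph with an ordered vertex set $V$. A {\em clique} is a nonempty set of pairwise adjacent vertices.

\begin{dfn}
A $\Gamma$-tuple of size $N$ is an element $x=(x_v)\in U(N)^V$. Its defect $\df x$ is the maximum of $\norm{[x_v,x_w]}$ over the edges $vw$. We denote by $U_\delta(\Gamma,N)$ the space of such tuples with $\df x\le\delta$. For the complete graph on $d$ vertices we speak of $d$-tuples and write $U_\delta(d,N)$.
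\end{dfn}

Thus $\Gamma$-tuples are approximate representations of the right-angled Artin group of $\Gamma$, for instance of $\mathbb Z^d$ or of $F_2\times F_2$. A $d$-tuple $x$ of small defect defines an almost flat bundle $E_x$ over the torus $Y=\mathbb R^d/\mathbb Z^d$. For a $\Gamma$-tuple $x$ and a clique $\sigma$ with an even number of vertices, the {\em Chern number} $\ch_\sigma(x)\in\mathbb Z$ is the integral of the Chern character of the bundle defined by $(x_v)_{v\in\sigma}$. For an edge it is, up to sign, the invariant of Exel and Loring \cite{EL}.

\begin{thm}\label{main}
There are $\delta_0,c,C>0$, depending only on $\Gamma$, such that for all $N$ and $0<\delta\le\delta_0$ the following holds.
\begin{enumerate}
\item Tuples $x,y\in U_\delta(\Gamma,N)$ are connected by a path in $U_{C\delta}(\Gamma,N)$ if and only if $\ch_\sigma(x)=\ch_\sigma(y)$ for all even cliques $\sigma$.
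\item One has $|\ch_\sigma(x)|\le CN\delta^{|\sigma|/2}$ on $U_\delta(\Gamma,N)$. Any integers $m_\sigma$ with $|m_\sigma|\le cN\delta^{|\sigma|/2}$ are the Chern numbers of a tuple in $U_\delta(\Gamma,N)$.
\end{enumerate}
\end{thm}

A continuous family of $d$-tuples over a finite simplicial complex $Z$ defines a class
$$
[E_x]\in K^0(Y\times Z)=\bigoplus_{\sigma\subset\{1,\ldots,d\}}K^{|\sigma|}(Z).
$$

\begin{thm}\label{fam}
There are $\delta_0,N_0,C$, depending only on $d$ and $Z$, with the following property. Let $\delta\le\delta_0$, $N\ge N_0$ and
$$
\varepsilon=C(\delta+1/N)^{1/((d+1)(d+4))}.
$$
Maps $x,y:Z\to U_\delta(d,N)$ are homotopic in $U_\varepsilon(d,N)$ if and only if $[E_x]=[E_y]$.
\end{thm}

\begin{thm}\label{groups}
Let $k\ge1$. There are $\delta_0,c,C>0$, depending only on $d$ and $k$, with the following property. Let $0<\delta\le\delta_0$ and
$$
C\delta^{-i}\le N\le c\delta^{-i-1}
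$$
for an integer $i\ge0$, and let $\varepsilon$ be as in Theorem \ref{fam} for $Z=S^k$. Then the image of $\pi_k(U_\delta(d,N),1)$ in $\pi_k(U_\varepsilon(d,N),1)$ is free abelian, with a basis indexed by the nonempty sets $\sigma\subset\{1,\ldots,d\}$ such that $|\sigma|\equiv k\pmod 2$ and $|\sigma|\le k+2i$.
\end{thm}

The estimate in Theorem \ref{main} has the best possible order. We do not know whether Theorem \ref{fam} holds with a linear estimate, or for all graphs.

Section \ref{history} recalls earlier work and treats the case of one fixed selfadjoint. Sections \ref{operations} and \ref{bundles} prepare the tools. Theorems \ref{main} and \ref{fam} are proved in Sections \ref{paths} and \ref{families}. In the last section we take spheres as an example and obtain Theorem \ref{groups}.

\section{Homotopies of almost commuting operators}\label{history}

Almost commuting unitaries need not be close to commuting ones \cite{Voi}. For pairs the invariant of \cite{EL} is the only obstruction \cite{ELP,GL}.

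The homotopy question arose in Manuilov's work on diagonalization \cite{Man}. In a class of $C^*$-algebras containing the matrix algebras, he connected a unitary $u$ with $\norm{[u,h]}\le\delta$, where $h=h^*$, to $1$ by a path with commutators at most $C\delta^{1/4}$. He expected the exponent to be optimal. He also proposed this lemma as a step towards deforming almost commuting unitaries with zero obstruction to commuting ones. For pairs such deformations were constructed by Bratteli, Elliott, Evans and Kishimoto \cite{BEEK}. Dor-On, Hall and Kachkovskiy \cite{DHK} obtained the bound $C\delta^{2/5}$ for matrices. These results keep one of the two operators fixed, which Theorem \ref{main} does not do.

For longer tuples, the classification results known to us are qualitative. They either allow direct summands of unrestricted size or take place in infinite-dimensional algebras. Dadarlat and Loring \cite{DL} identified homotopy classes of asymptotic representations of connected spaces with $K$-homology. Lin \cite{Lin} treated approximate homotopy in simple $C^*$-algebras. Recently Willett \cite{Wil} and Bunke \cite{Bun} described, for large classes of groups, the Grothendieck groups and group completions of approximate representations in the limit of vanishing defect; see \cite{Wil} also for independent work of Dadarlat--Glebe and Weinberger--Wu--Yu. The case $i=0$ of Theorem \ref{groups} gives the same groups as Segal's description of commuting tuples by connective $K$-homology \cite{Seg}. This leaves the following question, which our theorems address.

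\medskip\noindent
{\bf Problem.} Classify almost commuting tuples up to homotopy in a fixed matrix size, with estimates independent of that size.

\medskip
The exponent is $1$ already in Manuilov's setting. The proof cuts along the spectrum of $h$, as in \cite{BEEK}. It is not needed later.

\begin{prop}
Let $A$ be a unital $C^*$-algebra of real rank zero and stable rank one in which all corners $pAp$ have connected unitary groups. If $h=h^*\in A$, $u\in A$ is unitary and $\norm{[u,h]}\le\delta$, where $\delta>0$, then there is a unitary path from $u$ to $1$ with $\norm{[u(t),h]}\le C\delta$. The constant $C$ is absolute.
\end{prop}

\pf We may assume that $h$ has finite spectrum. After rescaling $h$ we may assume that $\delta$ is a small absolute constant, and we need commutators $O(1)$. Let $q_j$ and $p_j$ be the spectral projections of $h$ for $[j,j+1)$ and $(-\infty,j)$. Put $a=\int\phi(t)e^{ith}ue^{-ith}dt$, where $\phi$ is a Schwartz function of integral $1$ whose Fourier transform is supported in $(-1,1)$. Then $a-u=O(\delta)$, and $q_iaq_j=0$ for $|i-j|\ge2$.

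It follows that $up_ju^*=p_{j-1}+f_j+O(\delta)$ for a projection $f_j\le e_j:=q_{j-1}+q_j$. By cancellation of projections, some unitary $w_j\in e_jAe_j$ conjugates $f_j$ to $q_{j-1}$. Put $w=\sum_{j\ \rm even}w_j$. Then $[wa,p_j]=O(\delta)$ for even $j$. Since $wa$ is a band matrix of bounded width, it is within $O(\delta)$ of a unitary $w'$ commuting with all these $p_j$. So $u=w^*w'+O(\delta)$. Connect $u$ to $w^*w'$ by the unitary parts of a segment, and connect $w$ and $w'$ to $1$ inside their blocks. On each block $h$ is within $1$ of a scalar, so all commutators are $O(1)$.\q

\section{Operations on almost commuting tuples}\label{operations}

From now on $C$ and $c$ denote constants depending only on $\Gamma$ or $d$, and on $Z$ for families. The notations $a\lesssim b$ and $O(b)$ involve such constants. When a construction requires the defect to be small, we assume it to be less than such a constant.

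Write $x\sim y$ {\em with order} $(\eta,M)$ if $x$ and $y$, completed by identity blocks to size $M$, are connected in $U_\eta(\Gamma,M)$. Unitarily equivalent tuples are connected without changing the defect. Concatenation of any number of homotopies does not increase the order.

The unitary part of an invertible matrix $a$ is $a|a|^{-1}$. If $\df x\le\eta$ and $\norm{x_v-y_v}\le\eta$ for all $v$, the unitary parts of the segment from $x$ to $y$ form a path of defect $O(\eta)$. If $Q$ is a projection with $\norm{(x_v-1)(1-Q)}\le\eta$ for all $v$, the unitary parts of $Qx_vQ$ form a tuple of size $\rank Q$, the {\em truncation} of $x$ to $Q$. Its sum with $1-Q$ is within $O(\eta)$ of $x$.

For $\tau\subset V$ let $x|_\tau$ be obtained by replacing $x_v$ by $1$ for $v\notin\tau$. Let $x_\tau=(x_v)_{v\in\tau}$ be the tuple for the induced subgraph. All constructions in this section are continuous in $x$, so they also apply to families. The next lemma is the usual rotation homotopy (cf.\ \cite{DL}).

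\begin{lem}\label{inv}
A tuple $x$ of size $N$ has an inverse $\ov x$ of size $(2^{|V|}-1)N$ with $\df\ov x\le\df x$, and there is a path $H_s(x)$ from $x\oplus\ov x$ to $1$ of defect at most $2\df x$. The entries of $H_s(x)$ are $*$-polynomials in $x$, smooth in $s$ and constant near $s=0,1$. If $x_v=1$, then $H_s(x)_v=1$ for all $s$.
\end{lem}

\pf Let $x^{(v)}$ be $x$ with $x_v$ replaced by $x_v^*$. Let $O_s$ be the scalar rotation of $\mathbb C^N\oplus\mathbb C^N$ by the angle $\pi s/2$. In $x\oplus x^{(v)}$ replace the coordinate $v$ by $(x_v\oplus1)O_s(1\oplus x_v^*)O_s^*$. This is a path of defect at most $2\df x$ to two copies of $x|_{V\setminus v}$. Repeat this for each copy with the next vertex, and so on. Let $\ov x$ be the sum of all the added tuples, and reparametrize the path.\q

Define
$$
Px=\bigoplus_{|V\setminus\tau|\ \rm even}x|_\tau\ \oplus\bigoplus_{|V\setminus\tau|\ \rm odd}\ov{x|_\tau}.
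$$
This operation respects paths, and respects direct sums up to a permutation. Call a tuple or family {\em degenerate} if one of its coordinates is identically $1$.

Write $x\equiv y$ {\em with order} $(\eta,M)$ if there is a finite chain $x=x^0,x^1,\ldots,x^l=y$ with $x^j\oplus a^j\sim x^{j+1}\oplus b^j$ of that order, where $a^j,b^j$ are sums of degenerate tuples. The length of the chain is not restricted. Note that $Px$ is the sum of $x$ and degenerate tuples.

\begin{lem}\label{proj}
\begin{enumerate}
\item If $x\equiv1$ with order $(\eta,M)$, then $Px\sim1$ with order $(2\eta,CM)$.
\item A tuple $x$ of size $N$ satisfies $x\sim\bigoplus_\sigma Px_\sigma$ with order $(2\df x,CN)$. The sum is over the cliques, and $Px_\sigma$ is extended by $1$ outside $\sigma$.
\end{enumerate}
\end{lem}

\pf If $a_v=1$, the terms of $Pa$ indexed by $\tau$ and $\tau\cup\{v\}$ cancel, so $Pa\sim1$. Applying $P$ to each link of the chain gives 1.

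For 2, first sum $Px_\tau$ over all $\tau\subset V$. The result contains $x$ once, and for each $\rho\ne V$ equally many copies of $x|_\rho$ and inverses of it. So it is homotopic to $x$. Suppose now that $\tau$ contains nonadjacent vertices $v,w$. For $\rho\subset\tau\setminus\{v,w\}$, conjugating only the coordinate $w$ by $O_s$ gives
$$
x|_{\rho\cup\{v,w\}}\oplus x|_\rho\sim x|_{\rho\cup\{v\}}\oplus x|_{\rho\cup\{w\}}
$$
without increasing the defect. Hence $Px_\tau\sim1$.\q

Let $\T$ be the unit circle. For a $d$-tuple $x$ and a smooth matrix function $F$ on $\T^d$ put
$$
F(x)=\sum_{k\in\mathbb Z^d}\widehat F(k)\otimes x^k,\qquad x^k=x_1^{k_1}\cdots x_d^{k_d}.
$$
Since $\norm{x^kx^l-x^{k+l}}\le|k|_1|l|_1\df x$, this calculus respects products and adjoints up to $O(\df x)$. The constants depend on finitely many derivatives of the functions. For functions of one variable,
\begin{equation}\label{comm}
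\norm{[f(x_v),g(x_w)]}\le\df x\cdot\sum_k|k\widehat f(k)|\cdot\sum_k|k\widehat g(k)|.
\end{equation}
If $F:\T^d\to U_0(d,K)$ is a smooth family of commuting tuples, let $F\langle x\rangle$ consist of the unitary parts of the $F_v(x)$. It has defect $O(\df x)$ and differs from $F(x)$ by $O(\df x)$.

\begin{lem}\label{Pi}
There is a smooth family $\Pi:\T^d\to U_0(d,K)$ such that $\Pi(\lambda)=1$ whenever some $\lambda_v=1$, and $\Pi\langle x\rangle\equiv x$ with order $(C\df x,CN)$ for every $x$ of size $N$ and small defect.
\end{lem}

\pf Take a smooth map $f:\T\to\T$ of degree one which equals $1$ on an open arc $I\ni1$. Take a smooth function $s:\T\to[0,1]$ supported in $I$ with $s(1)=1$. For a fixed $v$, let $\lambda'$ and $\lambda^0$ be obtained from $\lambda$ by replacing $\lambda_v$ by $f(\lambda_v)$ and by $1$. For a family $F$ put
\begin{equation}\label{D}
D_vF(\lambda)=\begin{cases}H_{s(\lambda_v)}(F(\lambda^0)),&\lambda_v\in I,\\ F(\lambda')\oplus\ov{F(\lambda^0)},&\lambda_v\notin\operatorname{supp}s.\end{cases}
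\end{equation}
The formulas agree where both apply. The family $D_vF$ equals $1$ on $\{\lambda_v=1\}$, and on each $\{\lambda_w=1\}$ where $F$ does. Deforming $s$ to $0$ and then $f$ to the identity connects $D_vF$ to $F(\lambda)\oplus\ov{F(\lambda^0)}$. All this preserves smoothness and exact commutation.

Suppose that $F_w=1$ on $\{\lambda_w=1\}$ for every $w$. Then $D_vF$ has the same property, and the summand $\ov{F(\lambda^0)}$ is degenerate. Therefore $(D_vF)\langle x\rangle\equiv F\langle x\rangle$. Starting with $F(\lambda)=\lambda$, put $\Pi=D_1\cdots D_dF$.\q

\section{On almost flat bundles}\label{bundles}

By a bundle we mean a Hermitian bundle over $Y=\mathbb R^d/\mathbb Z^d$ with a unitary connection. Let $\kappa(E)$ be the supremum of the norm of its curvature. Parallel transports by the vectors $e_v/n$ form a $d$-tuple $R_n(E)$ on $\bigoplus_{a\in(\mathbb Z/n)^d}E_{a/n}$. It has size $n^d\rank E$, and
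$$
\df R_n(E)\lesssim\kappa(E)/n^2.
$$
In particular $R_1(E)$ is the holonomy at $0$. Note that $R_m(E')=R_{mn}(E)$, where $E'$ is the direct image of $E$ under the covering $t\mapsto nt$, and that $\kappa(E')\le\kappa(E)/n^2$. This way of reducing curvature comes from \cite{GrL}.

The next two lemmas are a form of the known correspondence between approximate representations and almost flat bundles \cite{CGM,CD,Hun}. We include the formulas that we need.

\begin{lem}\label{E}
A $d$-tuple $x$ of size $N$ and small defect $\delta$ determines a smooth projection $e_x:Y\to M_K(M_N)$, with all derivatives bounded uniformly in $x$ and $N$. Its range $E_x$, with the connection $e_x\circ d$, satisfies $\kappa(E_x)\lesssim\delta$. There are unitary frames $W(t):\mathbb C^N\to(E_x)_t$, $t\in\mathbb R^d$, such that on bounded sets
$$
\nabla W=O(\delta),\qquad W(t+e_v)=W(t)x_v+O(\delta).
$$
The construction is continuous in $x$ and respects direct sums.
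\end{lem}

\pf Choose real functions $\psi_1,\ldots,\psi_K\in C_c^\infty(\mathbb R^d)$ with supports of diameter less than $1$ and $\sum_{j,a}\psi_j(t-a)^2=1$, where $a\in\mathbb Z^d$. Let $w(t,\lambda)$ be the column with entries $\sum_a\psi_j(t-a)\lambda^a$, and let $p=ww^*$. Then
$$
w^*w=1,\quad w^*\partial w=0,\quad w(t+e_v,\lambda)=w(t,\lambda)\lambda_v,\quad p[\partial_ip,\partial_jp]p=0,
$$
the derivatives being taken in $t$.

Substitute $x$ for $\lambda$. The selfadjoint part $b$ of $p(t,x)$ satisfies $b^2-b=O(\delta)$ in the $C^1$-norm. Its spectral projection $e_x$ near $1$ equals $b+(b^2-b)g(b)$, with $g$ holomorphic near $\{0,1\}$. So $e_x-p(\cdot,x)=O(\delta)$ in the $C^1$-norm. Let $W(t)$ be the unitary part of $e_x(t)w(t,x):\mathbb C^N\to(E_x)_t$. The displayed identities hold for $W$ and $e_x$ up to $O(\delta)$, which gives the assertions.\q

\begin{lem}\label{compare}
Let $\eta$ be small and $\kappa(E),\kappa(E')\le\eta$. Suppose that a unitary $E_0\to E'_0$ intertwines the holonomy tuples up to $\eta$. Then $E\cong E'$, and $R_n(E)\sim R_n(E')$ with order $(C\eta/n^2,n^d\rank E)$ for every $n$.
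\end{lem}

\pf Extend the given unitary to a section $\Psi_0$ of $\operatorname{Hom}(E,E')$ over $\mathbb R^d$ by parallel transport along rays. The curvature and holonomy bounds give $\nabla\Psi_0=O(\eta)$ and $\Psi_0(t+a)-\Psi_0(t)=O(\eta)$ for bounded $t$ and bounded $a\in\mathbb Z^d$. Take $\psi\in C_c^\infty(\mathbb R^d)$ with $\sum_a\psi(t+a)=1$. The section $\sum_a\psi(t+a)\Psi_0(t+a)$ is periodic, is within $O(\eta)$ of a unitary, and has covariant derivative $O(\eta)$.

Its unitary part identifies the two bundles so that the connections differ by a form $A=O(\eta)$. The curvature of the linear interpolation of the connections is $(1-s)F+sF'-s(1-s)A\wedge A=O(\eta)$, where $F,F'$ are their curvatures. Apply $R_n$ to this path.\q

The isomorphism just constructed depends continuously on the data. It shows that the restriction of $E_x$ to the coordinate subtorus $\mathbb R^\sigma/\mathbb Z^\sigma$ is $E_{x_\sigma}$. It also shows that if $x_v=1$, then $E_x$ is pulled back from the torus without the coordinate $v$.

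So the Chern numbers are additive and invariant under homotopies of small defect, and $\ch_\sigma(x)=0$ if $x_v=1$ for some $v\in\sigma$. The Chern--Weil formula gives $|\ch_\sigma(x)|\lesssim N(\df x)^{|\sigma|/2}$. Together with the rank they determine the class of $E_x$ in $K^0(Y)$. For a $d$-tuple, $Px$ has the same top Chern number as $x$, and its other Chern numbers are zero.

Put $R_nx=R_n(E_x)$, written in the frames $W(a/n)$, $0\le a_v<n$. This is a tuple of size $n^dN$ depending continuously on $x$.

\begin{lem}\label{refine}
Let $x$ have size $N$ and defect at most $\delta$, and let $\delta,\eta$ be small.
\begin{enumerate}
\item $R_nx\equiv x$ with order $(C\delta,n^dN)$. This also holds for families.
\item If $x\equiv y$ with order $(\eta,M)$, then $R_nx\equiv R_ny$ with order $(C\eta/n^2,n^dM)$.
\item $R_nR_2x\sim R_{2n}x$ with order $(C\delta/n^2,(2n)^dN)$.
\end{enumerate}
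\end{lem}

\pf 1. By Lemma \ref{E}, $R_nx$ is within $O(\delta)$ of the tuple $(s_vB_v)$ on $(\mathbb C^n)^{\otimes d}\otimes\mathbb C^N$. Here $s_v$ is the cyclic shift in the $v$-th factor, and $B_v$ equals $x_v$ where $a_v=n-1$ and $1$ elsewhere. Deform each $s_v$ to $1$ inside the unitary group of its factor. The defect stays at most $\delta$. The final tuple $(B_v)$ is the sum of one copy of $x$ and degenerate tuples.

2. The operation $R_n$ respects paths and sums, so it suffices to consider a degenerate summand $a$, say with $a_v=1$. By Lemma \ref{compare} we may replace $E_a$ by a bundle pulled back from the torus without the coordinate $v$. The $v$-th transport is then a scalar cyclic shift commuting exactly with the other transports. It can be deformed to $1$ through functions of itself.

3. The direct image $E'$ of $E_x$ under $t\mapsto2t$ has holonomy $R_2x$, and $R_n(E')=R_{2n}x$. Apply Lemma \ref{compare} to $E'$ and $E_{R_2x}$.\q

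\begin{lem}\label{base}
Let $x$ be a family over $Z$ of $d$-tuples of size $M$ and small defect. If $E_x$ is stably trivial over $Y\times Z$, then $R_nx\sim1$ with order $(C/n^2,Cn^dM)$ for every $n$.
\end{lem}

\pf For a smooth projection $e:Y\to M_L$, let $\widetilde R_n(e)$ be the tuple on $(\mathbb C^n)^{\otimes d}\otimes\mathbb C^L$ given by parallel transport on the range of $e$ and by $1$ on its complement. It depends continuously on $e$ in the $C^1$-norm. Its defect is $O(\sup\norm{\partial e}^2/n^2)$.

We have $\widetilde R_n(e_x)\sim R_nx$, since the isometry formed by the frames $W(a/n)$ can be rotated to a constant isometry in a space of twice the size. Also $\widetilde R_n(1)\sim1$, since this is a constant commuting tuple. By Lemma \ref{inv} it now suffices to connect $e_x\oplus f$ to $1_M\oplus f$, for some projection $f$ on $Y$, through projections of size $O(M)$ with derivatives $O(1)$ in $t$. Zero blocks may be added.

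Let $B=\prod_xC(Z,M_M)$, the product being over all families as in the statement, of all sizes. The $e_x$ form a single smooth projection $e$ with values in matrices over $B$. By Bott periodicity,
$$
[e]-[1]=\sum_{\sigma\subset\{1,\ldots,d\}}\beta_\sigma\times b_\sigma,\qquad b_\sigma\in K_{|\sigma|}(B),
$$
where the $\beta_\sigma$ are the standard generators of $K^*(Y)$. Each term has the form $([a_\sigma^+]-[a_\sigma^-])\times([p_\sigma]-[1_l])$, where the $a_\sigma^\pm$ are smooth scalar matrix projections on $Y$ and we may take $l>\dim Z$. For even $\sigma$, $p_\sigma$ is a projection over $B$. For odd $\sigma$, it is the standard loop of projections, in one variable $t_v$, associated with a unitary $w_\sigma\in U_l(B)$. This loop is constant when $w_\sigma=1$, and its derivative is bounded independently of $w_\sigma$.

Hence, for some $m$, the projections
$$
e\oplus1_m\oplus\bigoplus_\sigma(a_\sigma^-\otimes p_\sigma\oplus a_\sigma^+\otimes1_l),\qquad
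1\oplus1_m\oplus\bigoplus_\sigma(a_\sigma^+\otimes p_\sigma\oplus a_\sigma^-\otimes1_l)
$$
are equivalent by a partial isometry, which can be chosen smooth in $t$. After adding zeros they are connected by a rotation. The size and the derivatives in $t$ of this homotopy are bounded simultaneously for all $x$.

Now fix $x$. By assumption the image of each $b_\sigma$ in $K^{|\sigma|}(Z)$ is zero. Since $lM>\dim Z$, we are in the stable range. So the $x$-component of $p_\sigma$ for even $\sigma$, and that of $w_\sigma$ for odd $\sigma$, can be deformed to $1_l$ within size $O(M)$. These deformations may be long, but they keep the derivatives in $t$ bounded. They bring the two projections to the required form.\q

\section{Connecting tuples with the same Chern numbers}\label{paths}

Lemma \ref{base} with $n\asymp\delta^{-1/2}$ gives homotopies of defect $O(\delta)$, but multiplies the size by $\delta^{-d/2}$. We therefore first reduce the size by this factor.

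\begin{prop}\label{key}
Let $x$ be a $d$-tuple of size $N$ with $\df x\le\delta$, where $\delta>0$ is small. If $d$ is even, suppose that its top Chern number is zero. Then $x\equiv1$ with order $(C\delta,CN)$.
\end{prop}

\pf For a smooth function $f$ on $\mathbb R$ which has one constant value outside $[-2,2]$, and for real $n\ge1$, put $f_n(e^{it})=f(nt)$, $|t|\le\pi$. Then $\sum_k|k\widehat{f_n}(k)|\lesssim n$. Fix a smooth map $\theta:\mathbb R\to\T$ which equals $1$ outside $[-1,1]$ and winds once. For a {\em center} $\zeta\in\T^d$ put
$$
y_v(n)=\theta_n(\ov\zeta_vx_v),\qquad X_n=\Pi\langle y(n)\rangle.
$$
By (\ref{comm}) both tuples have defect $O(n^2\delta)$. We use only $n\le2c_0\delta^{-1/2}$, where $c_0$ is a small constant. Deforming the circle maps to the identity connects $y(1)$ to $x$. So $X_1\equiv x$ with order $(C\delta,CN)$, by Lemma \ref{Pi}.

\subsection*{First step: localization}

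Let $B(\zeta,\rho)$ denote a closed ball in $\T^d$ for the maximum of the angular distances.

\begin{lem}\label{local}
There is a positive measure $\mu$ of mass $N$ on $\T^d$, depending continuously on $x$ in total variation, with the following property. For every center $\zeta$ and $1\le n\le c_0\delta^{-1/2}$ there is a projection $Q\in M_N$ with
$$
\rank Q\le4\mu(B(\zeta,2/n))
$$
such that $\norm{((X_{n'})_v-1)(1-1_K\otimes Q)}\lesssim n^2\delta$ for all $v$ and all $n\le n'\le2n$.
\end{lem}

\pf Take a smooth function $g:\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $G_v=g_n(\ov\zeta_vx_v)$ and $G=G_1\cdots G_d$. Let $Q$ be the spectral projection of $G^*G$ for $[1/2,1]$.

Since $\Pi=1$ when some $\lambda_v=1$, inclusion--exclusion gives, for $y=y(n')$,
$$
\Pi(y)-1=\sum_k\widehat\Pi(k)\otimes(y_1^{k_1}-1)\cdots(y_d^{k_d}-1).
$$
We have $(y_w^k-1)G_w=y_w^k-1$ and $[y_v^k,G_w]=O(|k|n^2\delta)$. Therefore $(\Pi(y)-1)(1-G_w)=O(n^2\delta)$ for every $w$, and so $(\Pi(y)-1)(1-G^*G)=O(n^2\delta)$. Since $1-G^*G\ge1/2$ on the range of $1-Q$, the norm estimate follows.

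Put $r=\sqrt\delta$. Take a smooth real function $\phi$ on $\T$, supported within distance $r$ of $1$, with $\int\phi^2=1$ and $\sum k^2|\widehat\phi(k)|^2\lesssim r^{-2}$. Define
$$
A(\lambda)=\phi(\ov\lambda_1x_1)\cdots\phi(\ov\lambda_dx_d),\qquad
\Phi(F)=\int_{\T^d}F(\lambda)A(\lambda)^*A(\lambda)\,d\lambda.
$$
Integrating in $\lambda_1,\lambda_2,\ldots$ successively shows that $\Phi(1)=1$. Let $\mu=\Tr\circ\Phi$.

Let $u$ be unitary and let $f:\T\to[0,1]$ have Lipschitz constant $O(n)$. For every matrix $X$,
\begin{equation}\label{hus}
\norm{\int_\T f(\lambda)\phi(\ov\lambda u)X\phi(\ov\lambda u)\,d\lambda-f(u)X}\lesssim nr\norm X+\norm{[u,X]}/r.
\end{equation}
Indeed, $\int f(\lambda)\phi(\ov\lambda u)^2d\lambda=f(u)+O(nr)$. The remaining term is estimated by the Cauchy--Schwarz inequality and the Parseval identity
$$
\int\big|[X,\phi(\ov\lambda u)]\big|^2d\lambda=\sum_k|\widehat\phi(k)|^2\,\big|[X,u^k]\big|^2\lesssim r^{-2}\norm{[u,X]}^2.
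$$

Take $F(\lambda)=\prod_vg_n(\ov\zeta_v\lambda_v)^2$. Apply (\ref{hus}) successively with $u=x_v$ and $X=G_{v-1}^2\cdots G_1^2$, noting that $[x_v,X]=O(n\delta)$. The integral in (\ref{hus}) is a contraction in $X$, so the errors add up. We get
$$
\Phi(F)=G_d^2\cdots G_1^2+O(n\sqrt\delta)=G^*G+O(c_0).
$$
For small $c_0$ this implies $Q\Phi(F)Q\ge Q/4$. Hence $\rank Q\le4\Tr\Phi(F)\le4\mu(B(\zeta,2/n))$.\q

By the weak type inequality for the Hardy--Littlewood maximal function, there is a center $\zeta$ such that
$$
\mu(B(\zeta,\rho))\lesssim N\rho^d\qquad\mbox{for all }\rho>0.
$$
We fix it. This choice is analogous to the choice of a center of projection in \cite{FF}.

Let $m_*$ be the largest integer with $2^{m_*}\le c_0\delta^{-1/2}$. For $0\le m\le m_*$ let $Q_m$ be the projection given by Lemma \ref{local} for $n=2^m$. Let $T_m$ be the truncation of $X_{2^m}$ to $1_K\otimes Q_m$; size zero is allowed. Then $T_m$ has size $O(2^{-md}N)$ and defect $O(4^m\delta)$. Moreover $T_0\equiv x$ with order $(C\delta,CN)$.

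For $m<m_*$ truncate the path $X_n$, $2^m\le n\le2^{m+1}$, to $1_K\otimes(Q_m\vee Q_{m+1})$. Its ends are within $O(4^m\delta)$ of $T_m\oplus1$ and $T_{m+1}\oplus1$. Thus
\begin{equation}\label{step}
T_m\sim T_{m+1}\quad\mbox{with order }(C4^m\delta,\ C2^{-md}N).
\end{equation}

\subsection*{Second step: return to the original scale}

By (\ref{step}) and Lemma \ref{refine}(1), we have $T_m\equiv R_2T_{m+1}$ with order $(C4^m\delta,C2^{-md}N)$. Apply $R_{2^m}$. By parts 2 and 3 of that lemma,
$$
R_{2^m}T_m\equiv R_{2^m}R_2T_{m+1}\sim R_{2^{m+1}}T_{m+1}
$$
with order $(C\delta,CN)$, where $C$ does not depend on $m$. Also $T_0\equiv R_1T_0$ with this order. Concatenating these relations, we obtain
$$
x\equiv R_nT\quad\mbox{with order }(C\delta,CN),\qquad n=2^{m_*},\quad T=T_{m_*}.
$$

\subsection*{Third step: contraction}

By (\ref{step}) we have $T\equiv x$ with defect $O(c_0^2)$. So for even $d$ the top Chern number of $T$ is zero. For either parity all Chern numbers of $PT$ vanish, and $E_{PT}$ is stably trivial.

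The size of $PT$ is $O(n^{-d}N)$, and $n^{-2}\asymp\delta$. Lemma \ref{base}, with $Z$ a point, gives $R_nPT\sim1$ with order $(C\delta,CN)$. By Lemma \ref{refine}(2), $R_nT\equiv R_nPT$ with the same order. This proves the proposition.\q

\noindent{\bf Proof of Theorem \ref{main}.}
Let $x',y'$ be $\Gamma$-tuples of size at most $M$ and small defect at most $\eta$, with equal Chern numbers. The tuple $x'\oplus\ov{y'}$ has zero Chern numbers. Apply Proposition \ref{key} to its restriction to each clique, and then both parts of Lemma \ref{proj}. We get $x'\oplus\ov{y'}\sim1$. Hence
\begin{equation}\label{stable}
x'\sim x'\oplus\ov{y'}\oplus y'\sim y'\quad\mbox{with order }(C_1\eta,C_1M),
\end{equation}
where $C_1$ depends only on $\Gamma$.

Now let $x,y\in U_\delta(\Gamma,N)$ have equal Chern numbers. Fix an integer $l\ge C_1|V|$ and divide $\T$ into $l$ equal half-open arcs. For each $v$, one of them contains at most $N/l$ eigenvalues of $x_v$. Choose a smooth map $f_v:\T\to\T$ of degree one equal to $1$ outside that arc, and a smooth homotopy from the identity to $f_v$, with bounds depending only on $l$. By (\ref{comm}) this connects $x$ to $(f_v(x_v))$ with defect $O(\delta)$.

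The ranges of the matrices $f_v(x_v)-1$ span a reducing subspace of dimension at most $|V|N/l\le N/C_1$. So $x$ is connected in $U_{C\delta}(\Gamma,N)$ to a tuple $x'\oplus1$ with $x'$ of size at most $N/C_1$. Do the same for $y$. The homotopy (\ref{stable}) now fits into size $N$. This proves sufficiency in part 1. Necessity, for small $\delta_0$, and the upper bound in part 2 were noted in Section \ref{bundles}.

It remains to realize the Chern numbers. Let $\sigma$ be a clique with $2i$ vertices. On $\mathbb R^\sigma/\mathbb Z^\sigma$ take a line bundle $L$ with constant curvature and first Chern form $\sum_jdt_{2j-1}\wedge dt_{2j}$. Its top Chern number is $\pm1$. For a suitable $n\asymp\delta^{-1/2}$, the tuple $F_\sigma=R_n(L)$ has defect at most $\delta$ and size $O(\delta^{-i})$. It is the holonomy of the direct image of $L$, so by Lemma \ref{compare} its top Chern number is also $\pm1$.

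Extend $PF_\sigma$ by $1$ outside $\sigma$. Its only nonzero Chern number is $\ch_\sigma=\pm1$. Take $|m_\sigma|$ copies of this tuple or of its inverse, and sum over $\sigma$. The total size is $O(\sum|m_\sigma|\delta^{-|\sigma|/2})$, which is at most $N$ if $c$ is small.\q

\section{Continuous families}\label{families}

For a family, the arc with few eigenvalues used above depends on the parameter. We first spread the eigenvalues by a random perturbation.

We use three standard facts. First, a finite complex has arbitrarily fine subdivisions, for instance the edgewise ones, in which each simplex meets a bounded number of others. Second, suppose that independent random choices are made at the vertices, and that each simplex carries a bad event depending only on its vertices. By the Lov\'asz local lemma \cite{AS}, all bad events can be avoided if their probabilities are less than a constant depending only on that bound. Third, if $a\in C(Z,M_N)$ is positive and $\rank a(z)\ge m+\dim Z$ everywhere, then $1_m$ is Cuntz subequivalent to $a$ \cite[Theorem 3.15]{Toms}. In particular, there is a continuous isometry from $\mathbb C^m$ into the range of $a(z)$.

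\begin{lem}\label{compress}
Let $w>0$ be small, $0<r\le cw$, $\delta\le r^{d+4}$ and $N\ge Cw^{-3}$. Every map $x:Z\to U_\delta(d,N)$ is homotopic in $U_{Cr/w^2}(d,N)$ to a map $x'\oplus1$, where $x'$ has size $O(wN)$.
\end{lem}

\pf First consider a single tuple $x$. Choose smooth real functions $\psi_b$ on $\T$, indexed by a grid of mesh comparable to $r$, with $\sum\psi_b^2=1$. We require that $\psi_b$ be supported within $O(r)$ of $b$, that at most two be nonzero at each point, and that $\sum_k|k\widehat\psi_b(k)|\lesssim1/r$. For $b=(b_1,\ldots,b_d)$ put
$$
A_b=\psi_{b_1}(x_1)\cdots\psi_{b_d}(x_d),\qquad\chi_b=A_b^*A_b.
$$
Then $\sum\chi_b=1$. There are $O(r^{-d})$ indices $b$, and interchanging two factors costs $O(\delta/r^2)$. So rearranging factors in a sum over $b$ costs $O(r^2)$. Consequently
$$
\sum_b\chi_b^2\ge2^{-d}-O(r^2),\qquad\sum_b(x_v-b_v)\chi_b(x_v-b_v)^*=O(r^2),
$$
and the second estimate also holds with $x_v-b_v$ replaced by its adjoint.

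Put $\alpha=2^{-d-2}$, and let $Q_b$ be the spectral projection of $\chi_b$ for $[\alpha,1]$. We have $Q_b\le\chi_b/\alpha$ and $\chi_b^2\le Q_b+\alpha\chi_b$. Hence $\alpha\le\sum Q_b\le1/\alpha$ and $\sum\rank Q_b\le N/\alpha$. Let $\xi_1,\ldots,\xi_p$ be the union of orthonormal bases of the ranges of the $Q_b$. Put
$$
G=\frac\alpha2\sum_jg_j\xi_j\xi_j^*,
$$
where the $g_j$ are independent and uniform in $[0,1]$. Then $0\le G\le1/2$. Write $G=\sum G_b$ with $0\le G_b\le Q_b$. The identity
$$
[x_v,G]=\sum_b(x_v-b_v)Q_bG_b-\sum_bG_bQ_b(x_v-b_v)
$$
and the Cauchy--Schwarz inequality give $\norm{[x_v,G]}\lesssim r$.

Let $A$ be selfadjoint, let $s\in[1/(\dim Z+1),1]$, and let $I$ be an interval of length $O(w)$. Denote by $\nu$ the number of eigenvalues of $A+sG$ in $I$. We estimate $\nu$ by Wegner's argument \cite{Weg}. Take a smooth increasing function $f:\mathbb R\to[0,1]$ with $f'\gtrsim1/w$ on $I$. Since $\sum\xi_j\xi_j^*\ge\alpha$,
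$$
\nu\lesssim w\sum_j\frac\partial{\partial g_j}\Tr f(A+sG).
$$
By interlacing of eigenvalues, the integral of the $j$-th term in $g_j$ is at most $1$. So the expectation of $\nu$ is $O(wN)$. Changing one $g_j$ changes $\nu$ by at most $2$, and the bounded differences inequality \cite{AS} gives
\begin{equation}\label{weg}
\operatorname{Prob}(\nu>CwN)\le e^{-cw^2N}.
\end{equation}

Return to the family. Subdivide $Z$ so that $x$ varies by at most $r$ on each simplex. Choose independent matrices $G$ as above at the vertices, and extend linearly to a function $G(z)$. Then $[x_v(z),G(z)]=O(r)$.

At each point some barycentric coordinate is at least $1/(\dim Z+1)$. Conditioning on the other vertices, we can apply (\ref{weg}) to $\operatorname{Im}x_v(z)+G(z)$. Do this on a net of mesh $w$ in each simplex. The probability of failure on a simplex is $O(w^{-\dim Z}e^{-cw^2N})$, which is small. By the local lemma we can choose $G$ so that, for all $v$ and $z$, the matrix $\operatorname{Im}x_v(z)+G(z)$ has $O(wN)$ eigenvalues in $[-w,w]$.

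The unitary parts of $x_v+isG$, $0\le s\le1$, form a homotopy of defect $O(r)$. Denote its end by $(u_v)$. The matrix $T=x_v+iG$ has singular values in $[1/2,3/2]$, and $[T,T^*]=O(r)$. Hence $[u_v,|T|]=O(r)$ and
$$
\operatorname{Im}x_v+G=\operatorname{Im}T=|T|\operatorname{Im}u_v+O(r).
$$
So $\norm{(\operatorname{Im}T)\xi}\le w\norm\xi$ on the spectral subspace of $u_v$ for the arc $|\arg\lambda|\le w/4$. This subspace therefore has dimension $O(wN)$.

Deform $u_v$ to $\theta_1(u_v)$, and then through $\theta_n(u_v)$ to $y_v=\theta_{4/w}(u_v)$. By (\ref{comm}) the defect is $O(r/w^2)$. Each $y_v-1$ has rank $O(wN)$. Thus
$$
a=\Big(r^2-\sum_v|y_v-1|^2\Big)_+
$$
has rank at least $N-O(wN)$ everywhere. For some $l=O(wN)$ with $l>\dim Z$ there is then a continuous isometry $J(z)$ from $\mathbb C^{N-l}$ into the range of $a(z)$. It satisfies $\norm{(y_v-1)J}\le r$.

The Stiefel manifold of $(N-l)$-frames in $\mathbb C^N$ is $2l$-connected, so $J$ is homotopic to the constant standard frame. Lift this homotopy to $U(N)$, starting from $1$, and conjugate $y$ by the lift. Finally, truncate to the complementary $l$ coordinates.\q

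\noindent{\bf Proof of Theorem \ref{fam}.}
Let $x$ be a family of size $M$ and small defect at most $\eta$, with $E_x$ stably trivial. Then each $E_{x_\sigma}$ is stably trivial. By Lemmas \ref{refine}(1) and \ref{base}, $x_\sigma\equiv R_nx_\sigma\sim1$. Lemma \ref{proj} gives $x\sim1$. Arguing as in (\ref{stable}), we see that two families of size $M$ and defect at most $\eta$ with the same class satisfy
\begin{equation}\label{stabfam}
x'\sim y'\quad\mbox{with order }\big(C(\eta+n^{-2}),\ Cn^dM\big)\quad\mbox{for every }n.
\end{equation}

Put $w=c_1n^{-d}$ and $r=w^2n^{-2}$, with $c_1$ a small constant. The hypotheses of Lemma \ref{compress} hold if
$$
\delta+1/N\le c\,n^{-2(d+1)(d+4)}.
$$
Take the largest such $n$. Choosing $\delta_0$ and $N_0$ suitably, we may assume that $n$ is large. The lemma deforms $x$ and $y$, with defect $O(n^{-2})$, to families $x'\oplus1$ and $y'\oplus1$, where $x',y'$ have size $O(c_1n^{-d}N)$. For small $c_1$ the homotopy (\ref{stabfam}) fits into size $N$, and its defect $O(n^{-2})$ is the asserted one.

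Conversely, for small $\delta_0$ and large $N_0$ the bundle $E_x$ is defined throughout $U_\varepsilon(d,N)$. So its class is invariant under homotopies in this space.\q

\section{Example: families over spheres}

\noindent{\bf Proof of Theorem \ref{groups}.}
The components of $[E_x]-N$ define a homomorphism
$$
\pi_k(U_\delta(d,N),1)\longrightarrow\bigoplus_{\sigma\ne\emptyset}\widetilde K^{|\sigma|}(S^k)=\bigoplus_{\sigma\ne\emptyset,\ |\sigma|\equiv k\ (2)}\mathbb Z.
$$
The component for $\sigma=\emptyset$ is absent because $W(0)$ trivializes $E_x$ over $\{0\}\times S^k$. By Theorem \ref{fam}, the kernel consists exactly of the classes which die in $U_\varepsilon(d,N)$. It remains to find the image.

First we show that the $\sigma$-component vanishes if $j=|\sigma|\ge k+2i+2$. In this case $N\delta^{(j-k)/2}\le c$. Replace $x$ by $x_\sigma$, and put $n=c_0\delta^{-1/2}$. We look for a continuous center $\zeta(z)$ such that the measure $\mu_z$ of Lemma \ref{local} satisfies
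\begin{equation}\label{empty}
\mu_z(B(\zeta(z),2/n))<1/4\qquad\mbox{for all }z\in S^k.
\end{equation}

Subdivide $S^k$ so that $\mu_z$ varies by less than $1/8$ in total variation on each simplex. Choose the arguments of the centers at the vertices independently and uniformly in $[0,1]^j$, and interpolate linearly. At each $z$ the distribution of $\zeta(z)$ has bounded density. So the expected mass of a ball of radius $O(1/n)$ about $\zeta(z)$ is $O(Nn^{-j})$.

Apply Markov's inequality on a net of mesh $1/n$ in a simplex, which has $O(n^k)$ points. The probability that (\ref{empty}) fails somewhere on the simplex is $O(Nn^{k-j})=O(c)$. For small $c$ the local lemma gives the required center. By construction it is null-homotopic.

With this center the projection $Q$ of Lemma \ref{local} is zero at every $z$. So the family $X_n$ is within $O(c_0^2)$ of $1$, and $x_\sigma\equiv X_1\sim X_n\sim1$ with small defect. Degenerate families have zero top component. Hence the $\sigma$-component of $x$ is zero.

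Now let $j=|\sigma|\le k+2i$ and $j\equiv k\pmod2$. We construct a family $y$ of $j$-tuples over $\T^k$, of size $O(\delta^{-i})$ and defect at most $2^{-k}\delta$, whose bundle has top Chern number $\pm1$.

If $j\ge k$, let the first $k$ coordinates be the scalars $\lambda_1,\ldots,\lambda_k$. Let the others form the $(j-k)$-tuple $F$ from the proof of Theorem \ref{main}, with defect at most $2^{-k}\delta$; for $j=k$ there are no others and the size is $1$. The bundle is the product of the Poincar\'e line bundle and $E_F$.

If $j<k$, take a projection $p$ over $\T^{k-j}$ with top Chern number $1$, and put
$$
y_v(\lambda,\lambda')=\lambda_vp(\lambda')+1-p(\lambda'),\qquad(\lambda,\lambda')\in\T^j\times\T^{k-j}.
$$
The bundle is the product of the Poincar\'e line bundle and $p$, plus a bundle independent of $\lambda$.

Apply the operation (\ref{D}) in each of the $k$ parameters. Each application at most doubles the defect and multiplies the size by a constant. Up to homotopy it adds only a family independent of one parameter, so the top Chern number is unchanged. The resulting family equals $1$ whenever a parameter equals $1$. It therefore descends to a based map on $S^k$.

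Extend this map by $1$ outside $\sigma$ and complete it to size $N\ge C\delta^{-i}$. Its $\sigma$-component is $\pm1$, and its $\tau$-component is zero unless $\tau\subset\sigma$. These classes form a triangular system, so they generate all the summands with $|\sigma|\le k+2i$.\q

For example, take loops of almost commuting $5$-tuples. For $C\le N\le c/\delta$ the group in Theorem \ref{groups} is $\mathbb Z^5$, detected by the winding numbers of the five determinants. For $C/\delta\le N\le c/\delta^2$ each triple of matrices contributes one more generator, and the group is $\mathbb Z^{15}$. For $N\ge C/\delta^2$ the last generator appears, and the group is $\mathbb Z^{16}=K^1(\T^5)$.

\end{document}
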